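\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Pp}{\Pi^{\perp}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{A Strongly Polynomial Algorithm for Operator Scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\begin{abstract}
We show that operator scaling has a deterministic strongly polynomial algorithm. Given $m$ square matrices of order at most $n$, it finds an $\epsilon$-doubly stochastic scaling, or reports that the matrices are not scalable. The number of operations is polynomial in $n$, $m$ and $\log(1/\epsilon)$ and does not depend on the entries. For rational input, rounding keeps all numbers at polynomial bitlength. In the real number model the same bound on the number of operations holds for arbitrary real marginals and for all acyclic quivers. Such bounds were known for matrix scaling [Linial et al.\ 2000] and frame scaling [Dadush and Ramachandran 2024]. We follow the price adjustment scheme of Duan and Mehlhorn for Arrow-Debreu markets, with subspaces in place of sets of goods. The main new tool is a formula of polynomial size for the subspace whose price has to change.
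\end{abstract}

\section{Introduction}

This paper gives a strongly polynomial algorithm for the operator scaling problem of Gurvits~\cite{Gurvits}. The input consists of complex square matrices $A_1,\ldots,A_m$ and an accuracy $\epsilon$. The task is to find invertible matrices $g_1,g_2$ such that the matrices $\tilde A_a=g_2A_ag_1^{-1}$ are \emph{$\epsilon$-doubly stochastic}:
\[
\Big\|\sum_a \tilde A_a^*\tilde A_a-I\Big\|^2+\Big\|\sum_a\tilde A_a\tilde A_a^*-I\Big\|^2\le\epsilon^2 .
\]
The input is \emph{scalable} if this is possible for every $\epsilon>0$. The two sums are called the \emph{marginals}, and one may prescribe other values for them than the identity. The problem has applications to noncommutative identity testing, invariant theory and Brascamp-Lieb inequalities~\cite{GGOW,GGOWBL}.

Gurvits proposed to normalize the two marginals alternately. Garg, Gurvits, Oliveira and Wigderson~\cite{GGOW} proved that this takes time polynomial in the input length and $1/\epsilon$. Allen-Zhu, Garg, Li, Oliveira and Wigderson~\cite{AGLOW} replaced $1/\epsilon$ by $\log(1/\epsilon)$. For prescribed marginals, Franks~\cite{Franks} gave a randomized algorithm whose running time is polynomial in $1/\epsilon$. B\"urgisser et al.~\cite{BFGOWW} placed these methods in a general theory. In all of these results the bound on the number of iterations grows with the bitlength of the entries.

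Bounds that are independent of the entries are known in two special cases. Linial, Samorodnitsky and Wigderson~\cite{LSW} obtained one for scaling a nonnegative matrix to given row and column sums. For scaling a set of vectors (a frame), Diakonikolas, Tzamos and Kane~\cite{DTK} obtained one that is polynomial in $1/\epsilon$. Dadush and Ramachandran~\cite{DR} improved this to $\log(1/\epsilon)$ and to arbitrary marginals. In both cases at least one side of the scaling is diagonal. For operator scaling the question has remained open, to our knowledge even if a polynomial dependence on $1/\epsilon$ is allowed.

We answer it for a more general problem, the scaling of a representation of an acyclic quiver to arbitrary real demands (Section~\ref{sec:model}). The basic algorithm is described in Section~\ref{sec:algo}. It accepts any complex input and uses only $+,-,\times,/$ and comparisons. It needs $O(n^5\log(n/\epsilon))$ iterations, where $n$ is the total dimension, and each iteration takes a number of operations polynomial in $n$, $m$ and $\log(1/\epsilon)$ (Theorem~\ref{thm:main}). Operator scaling with prescribed real marginals reduces to this problem deterministically (Theorem~\ref{thm:marginals}).

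In Section~\ref{sec:poly} we show that, for doubly stochastic scaling of rational input, the numbers can be kept at polynomial bitlength (Theorem~\ref{thm:strong}). This step uses a rounding operation, so our algorithm is strongly polynomial in the same sense as that of~\cite{DR}. For general marginals we bound only the number of operations.

\subsection{Further Related Work}

Our starting point is the algorithm of Duan and Mehlhorn~\cite{DM} for linear Arrow-Debreu markets. It balances the surpluses of the agents as in~\cite{DPSV} and looks for a gap in the sorted surpluses. It then multiplies prices and flows on one side of the gap by a common factor, and measures progress by the $l_2$-norm of the surplus vector. Garg and V\'egh~\cite{GV} built a strongly polynomial market algorithm on it. A gap and the $l_2$-norm also drive the algorithms of~\cite{LSW,DTK,DR}. In~\cite{DTK} an eigenspace is rescaled, as in our algorithm. The off-diagonal error that this causes is identified in~\cite{DR} as an obstacle to geometric convergence.

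Doubly stochastic scalability can be \emph{decided} with polynomially many field operations by the algorithm of Ivanyos, Qiao and Subrahmanyam~\cite{IQS}, which does not produce a scaling. For quivers, scalability is semistability in the sense of King~\cite{King}. Iwamasa, Oki and Soma~\cite{IOS} decide it in time polynomial in the bitlength and in the magnitude of the integer demands, and in strongly polynomial time if all matrices have rank one. Murota and Soma~\cite{MS} extend the former result to quivers with self-loops. The other techniques that we borrow are credited where they are used.

\subsection{Model and Definitions}\label{sec:model}

An instance consists of the following data.
\begin{enumerate}
\item A directed multigraph (a quiver) with vertices $1,\ldots,k$ and $m$ arcs, each from a smaller to a larger vertex.
\item A space $V_i=\C^{n_i}$, $n_i\ge1$, for each vertex. We put $V=\bigoplus_iV_i$ and $n=\dim V\ge2$.
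\item A linear map $A_a:V_i\to V_j$ for each arc $a$ from $i$ to $j$. We regard it as an $n\times n$ matrix and write $A=(A_1,\ldots,A_m)$.
\item Real \emph{demands} $\sigma_i\in[-1,1]$ with $\sum_i\sigma_in_i=0$, and an accuracy $\epsilon\in(0,1]$.
\end{enumerate}
Complex numbers are stored as pairs of reals. By $\poly$ we mean a quantity bounded by a fixed polynomial in $n$, $m$ and $\log(1/\epsilon)$. For matrices, $\ip XY=\mathrm{Re}\tr X^*Y$ and $\norm X^2=\ip XX$; for tuples we sum over the components. Products and commutators of a tuple with a matrix are taken componentwise.

A matrix is \emph{graded} if it maps each $V_i$ to itself. A subspace $W$ is graded if $W=\bigoplus_i(W\cap V_i)$. We identify $\sigma$ with the graded matrix $\bigoplus_i\sigma_iI$ and write $\sigma(W)=\sum_i\sigma_i\dim(W\cap V_i)$. The same conventions apply to other vectors indexed by the vertices. A \emph{scaling} is an invertible graded matrix $g$, and it acts by $g\cdot A=gAg^{-1}$. The \emph{net inflow} and the \emph{surplus} of $A$ are
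\[
\mu(A)=\sum_a(A_aA_a^*-A_a^*A_a),\qquad r(A)=\mu(A)-\sigma .
\]
Both are graded and Hermitian and have trace zero. We look for a scaling with $\norm{r(g\cdot A)}\le\epsilon$. Doubly stochastic scaling is the case $k=2$, $\sigma=(-1,1)$. Stars give frame scaling and the scaling of Brascamp-Lieb data.

If $\Pi$ is the orthogonal projector onto a graded subspace and $\Pp=I-\Pi$, then
\begin{equation}\label{eq:cut}
\tr\Pi\mu(A)=\norm{\Pi A\Pp}^2-\norm{\Pp A\Pi}^2 .
\end{equation}
A graded subspace $W$ is \emph{closed} if $A_aW\subseteq W$ for all $a$. It is \emph{violating} if it is closed and $\sigma(W)<0$. For a closed subspace, (\ref{eq:cut}) is nonnegative. A violating $W$ therefore certifies that $\norm{r(g\cdot A)}\ge|\sigma(W)|/\sqrt n$ for all $g$.

We also need the bounds
\begin{equation}\label{eq:basic}
\norm A^2\le n^2(\norm{r(A)}+1),\qquad
\norm{\mu(A)-\mu(A')}\le2(\norm A+\norm{A'})\norm{A-A'} .
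\end{equation}
The first is obtained by summing (\ref{eq:cut}) over the closed subspaces $V_j\oplus\cdots\oplus V_k$. The second follows from the Cauchy-Schwarz inequality.

\subsection{Overview of our algorithm}

An iteration starts from a gap in the spectrum of the surplus. We first balance the surplus, using only scalings of moderate size. If this reduces the norm of the surplus noticeably, the iteration is over. Otherwise the subspace $U$ of high surplus is almost closed. We call the part of $A$ that leaves $U$ the \emph{leak}.

As in~\cite{DM}, we now want to multiply the prices on one side of the gap by a common factor $x$. The factor should be so large that the leak carries a good part of the surplus across the gap. It is roughly the inverse of the leak, which may be arbitrarily small. Unlike a set of goods, however, $U$ can be slightly misplaced, and the misplacement is also multiplied by $x$. So we must first move $U$ until its leak is almost stationary.

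The gap guarantees that the Gauss-Newton method squares the leak in every step until it is almost stationary. The number of such steps still depends on the entries. We remove this dependence by a \emph{jump}. If $A$ has a closed subspace near $U$, that subspace is given by an arithmetic circuit of polynomial size in the entries of $A$. If $A$ is merely close to having one, the same circuit finds a subspace whose leak is optimal up to a factor $2^{2^{\poly}}$. After polynomially many squarings such a factor no longer matters.

\section{The Algorithm}\label{sec:algo}

Let $A^0$ be the input and $c_0=1+\norm{A^0}^2$. We start with the scaling $\bigoplus_ic_0^{-i}I$. Afterwards $\norm A\le1$ and $\norm{r(A)}\le2+\sqrt n\le2n$. Let
\[
\Lambda=\text{the least power of two}\ge1000n^2/\epsilon,\qquad\beta=\Lambda^{-10}.
\]
Consider an iteration that begins with a tuple $A$, and let $r=r(A)$ and $\rho=\norm r\in(\epsilon,2n]$. By (\ref{eq:basic}), every tuple whose surplus has norm at most $2n$ has norm at most $\Lambda/4$. Let $\gamma$ be the power of two with
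\[
8n^{3/2}\gamma\le\rho<16n^{3/2}\gamma .
\]
Then $1/\Lambda\le\gamma\le1$. The eigenvalues of $r$ sum to zero, so they span an interval of length at least $\rho/\sqrt n$, and two consecutive ones differ by at least $8\gamma$. From approximate eigenvalues we obtain a rational \emph{threshold} $\tau$ such that $r$ has eigenvalues on both sides of $\tau$ and none in $(\tau-3\gamma,\tau+3\gamma)$. Note that $|\tau|\le\rho$.

Here and below we use that a real number of absolute value $\Lambda^{O(1)}$ can be rounded to $\poly$ bits by bisection. Any polynomial time computation on the rounded numbers then costs $\poly$ operations. Norms are compared through their squares.

\subsection{Balanced prices}

Let $y=\Lambda/\beta$ and $\lambda=2\gamma/y^2$. For a scaling $g=\bigoplus_ig_i$ put
\[
G(g)=\norm{g\cdot A}^2-2\sum_i(\sigma_i+\tau)\ln|\det g_i|+\lambda(\norm g^2+\norm{g^{-1}}^2).
\]
This value depends only on the \emph{price matrix} $P=g^*g$.

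\begin{definition}
A price matrix is \emph{balanced} if it minimizes $G$.
\end{definition}

The next proof is the box-constrained Newton method of~\cite{CMTV,AGLOW}.

\begin{lemma}\label{lem:balanced}
There is a unique balanced $P$. It satisfies $\norm P,\norm{P^{-1}}\le\Lambda^{O(1)}$ and
\begin{equation}\label{eq:opt}
r(P^{1/2}\cdot A)=\tau I+\lambda(P^{-1}-P).
\end{equation}
It can be computed up to any error $\Lambda^{-O(1)}$ with $\poly$ operations.
\end{lemma}

\begin{proof}
For a graded Hermitian $X$ let $\phi(t)=G(e^{tX}g)$. In an eigenbasis of $X$ one sees that $\phi$ is an affine function plus a nonnegative combination of exponentials $e^{\omega t}$ with $|\omega|\le4\norm X$. Moreover,
\[
\phi'(0)=2\ip X{r(g\cdot A)-\tau I+\lambda(gg^*-(gg^*)^{-1})},\qquad\phi''(t)\ge8\lambda\norm X^2 .
\]
A singular value $s$ of $g$ contributes at least $\lambda z-\Lambda\ln z$ to $G(g)$, where $z=\max(s^2,s^{-2})$. Hence $G(g)\le G(I)+1$ implies $\norm g,\norm{g^{-1}}\le\Lambda^{O(1)}$. This gives existence and the norm bounds. Strict convexity of $\phi$ gives uniqueness, and $\phi'(0)=0$ at $g=P^{1/2}$ gives (\ref{eq:opt}).

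Let $G(g)\le G(I)+1$ and $\Delta=G(g)-\min G$. There is an $X_0$ with $\norm{X_0}\le R=O(n\log\Lambda)$ such that $e^{X_0}g$ is a minimizer, and $\Delta\ge4\lambda\norm{X_0}^2$. Write $L(X)=\phi'(0)$ and $Q(X)=\phi''(0)$. These are a linear and a positive definite quadratic form. If $\norm X\le1/4$, then $e^{-t}Q(X)\le\phi''(t)\le e^tQ(X)$ for $t\ge0$, and so
\[
L(X)+Q(X)/3\le G(e^Xg)-G(g)\le L(X)+Q(X).
\]
By convexity, the middle term is at most $-\Delta/(4R)$ at $X=X_0/(4R)$. Therefore $L+Q\le-\Delta/(12R)$ at $X_0/(12R)$.

We start from $g=I$. In each step we minimize $L+Q$ over $\norm X\le1/4$ approximately~\cite{GLS} and replace $g$ by a rounding of $e^Xg$. With $O(\log\Lambda)$ bits of precision, a step replaces $\Delta$ by at most $(1-1/(12R))\Delta+\delta$, for any prescribed $\delta=\Lambda^{-O(1)}$. After $O(R\log\Lambda)$ steps, $\Delta\le24R\delta$. For small enough $\delta$ this makes $X_0$, and hence $g^*g-P$, as small as required.
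\end{proof}

Let $P$ be balanced, $A'=P^{1/2}\cdot A$ and $r'=r(A')$. Choose an orthonormal eigenbasis $(e_u)$ of $P$ with each $e_u$ in some $V_i$, and let $p_u$ be the eigenvalue of $e_u$. By (\ref{eq:opt}), $r'$ is diagonal in this basis, and its entry $r'_u$ is a decreasing function of $p_u$. The \emph{flow} from $u$ to $v$ is $f_{uv}=\sum_a|e_v^*A_ae_u|^2$. For $A'$ it is $f'_{uv}=f_{uv}p_v/p_u$.

\begin{lemma}\label{lem:drop}
$\norm r^2-\norm{r'}^2=\norm{r-r'}^2+2\sum_{u,v}|f_{uv}-f'_{uv}|\,|r'_u-r'_v|$.
\end{lemma}

\begin{proof}
The left side equals $\norm{r-r'}^2+2\ip{r-r'}{r'}$. The diagonal entry of $\mu(A)$ at $v$ is $\sum_u(f_{uv}-f_{vu})$, so $\ip{r-r'}{r'}=\sum_{u,v}(f_{uv}-f'_{uv})(r'_v-r'_u)$. In each term, both factors are zero or have the sign of $p_u-p_v$.
\end{proof}

For a graded subspace $U$ with orthogonal projector $\Pi$ we decompose any tuple as $A=A^\circ+B+C$, where
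\[
A^\circ=\Pi A\Pi+\Pp A\Pp,\qquad B=\Pi A\Pp,\qquad C=\Pp A\Pi .
\]
We call $\norm C$ the \emph{leak}. The surplus $r(A^\circ)$ commutes with $\Pi$.

\begin{definition}
A tuple $\hat A=\hat A^\circ+\hat B+\hat C$ is \emph{split} along $U\ne0,V$ if, with $\hat r=r(\hat A^\circ)$,
\begin{enumerate}
\item[(S1)] $\norm{\hat A^\circ}\le\Lambda/2$ and $\norm{\hat B},\norm{\hat C}\le\beta$;
\item[(S2)] $\hat r\succeq\tau+\gamma$ on $U$ and $\hat r\preceq\tau-\gamma$ on $U^\perp$;
\item[(S3)] $\norm{\hat r}^2\le\rho^2+\gamma^2/4$.
\end{enumerate}
\end{definition}

Since $\tr\hat r=0$, (S2) implies $\tr\Pi\hat r>0$. By (\ref{eq:cut}) applied to $\hat A^\circ$, we get
\begin{equation}\label{eq:neg}
\sigma(U)=-\tr\Pi\hat r<0 .
\end{equation}

\begin{lemma}\label{lem:split}
With $\poly$ operations we can find a scaling $g$ with $\norm g,\norm{g^{-1}}\le\Lambda^{O(1)}$ such that either $\norm{r(g\cdot A)}^2\le\rho^2-\gamma^2/(200n^2)$, or $g\cdot A$ is split along a subspace whose projector we also find. The scaling and the projector are rational with $\poly$ bits.
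\end{lemma}

\begin{proof}
We first argue with the exact balanced $P$. Let $D=\rho^2-\norm{r'}^2$. If $D\ge\gamma^2/(100n^2)$, take $g=P^{1/2}$.

Otherwise Lemma~\ref{lem:drop} gives $\norm{r-r'}\le\gamma$. So $r'$ has eigenvalues on both sides of $\tau$ and none in $(\tau-2\gamma,\tau+2\gamma)$. Let $U$ be spanned by the $e_u$ with $r'_u>\tau$, and write $A'=A'^\circ+B'+C'$. By (\ref{eq:opt}), $p_u\le y^{-2}$ for $e_u\in U$ and $p_v\ge y^2$ for $e_v\notin U$. Hence $\norm{B'}\le\norm A/y^2$. For such $u,v$ we also have $f'_{uv}-f_{uv}\ge f'_{uv}/2$ and $r'_u-r'_v\ge4\gamma$, so Lemma~\ref{lem:drop} gives $D\ge4\gamma\norm{C'}^2$. Thus $\norm{B'}^2$ and $\norm{C'}^2$ are both at most $\gamma/(400n^2)$.

Take $g=(y\Pi+\Pp)P^{1/2}$. Then $g\cdot A=A'^\circ+yB'+C'/y$, and (S1) holds with a factor two to spare. Since $r'$ commutes with $\Pi$, we have $r'=\hat r+\mu(B')+\mu(C')$. Therefore
\[
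\norm{\hat r-r'}\le\sqrt2(\norm{B'}^2+\norm{C'}^2)\le\gamma/(140n^2).
\]
This gives (S2) with $3\gamma/2$ in place of $\gamma$. With $\norm{r'}\le\rho<16n^{3/2}\gamma$ it also gives $\norm{\hat r}^2\le\rho^2+\gamma^2/6$.

In both cases every required inequality has slack $\Lambda^{-O(1)}$. The spectrum of $P$ lies in $[\Lambda^{-O(1)},\Lambda^{O(1)}]$, and in the second case it avoids $(y^{-2},y^2)$. So from the approximation in Lemma~\ref{lem:balanced} we can compute $P^{1/2}$, and in the second case a nearly orthonormal graded basis of a subspace close to $U$, to any accuracy $\Lambda^{-O(1)}$. We use the exact projector onto the span of this rational basis. The algorithm tests the first alternative and uses the second if the test fails.
\end{proof}

\subsection{Price and Flow Adjustment}

Fix a tuple $\hat A$ that is split along $U$. A \emph{shear} is a graded matrix $Y$ with $Y=\Pp Y\Pi$. To apply it means to apply the scaling $I+Y$, whose inverse is $I-Y$. Successive shears add up. The effect of a shear is
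\begin{equation}\label{eq:shear}
A^\circ\mapsto A^\circ+[Y,B],\qquad B\mapsto B,\qquad C\mapsto C-[A^\circ,Y]-YBY .
\end{equation}
Call $A$ \emph{near} if $\norm{A^\circ-\hat A^\circ}$, $\norm B$ and $\norm C$ are all at most $2\beta$. In that case (\ref{eq:basic}) gives
\begin{equation}\label{eq:near}
\norm{r(A^\circ)-\hat r}\le8\Lambda\beta\le\gamma/2 .
\end{equation}
The gap in the surplus makes $U$ rigid.

\begin{lemma}\label{lem:rigid}
If $A$ is near, then $\norm{[A^\circ,Y]}\ge\norm Y/\Lambda$ for every shear $Y$.
\end{lemma}

\begin{proof}
Expanding the squares gives
\[
\norm{[A^\circ,Y]}^2-\norm{[A^\circ,Y^*]}^2=\ip{\mu(A^\circ)}{Y^*Y-YY^*}.
\]
As $Y$ commutes with $\sigma$, we may replace $\mu(A^\circ)$ by $r(A^\circ)$. The positive semidefinite matrices $Y^*Y$ and $YY^*$ have trace $\norm Y^2$ and are supported on $U$ and $U^\perp$, respectively. By (S2) and (\ref{eq:near}), the right side is at least $\gamma\norm Y^2$.
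\end{proof}

A \emph{Newton step} applies the shear $Y$ that minimizes $\norm{C-[A^\circ,Y]}$. This is a linear least squares problem. Suppose that $A$ is near and has leak $c\le\beta$. Then $\norm{[A^\circ,Y]}\le c$, and so $\norm Y\le\Lambda c$. By (\ref{eq:shear}), $A^\circ$ moves by at most $4\Lambda\beta c$, and the new leak $c'$ is at most $2\beta$. We say that the step \emph{stalls} if $c'\ge c^2>0$.

After a step that stalls we make a \emph{price step}. We choose $x$ with $\gamma/4\le(xc')^2\le\gamma$ and apply the scaling $\Pi+x\Pp$. Note that $x\ge1$. No square root is needed: the largest real or imaginary part of an entry of the new block $C$, in absolute value, is within a factor $2mn$ of $c'$, and $O(\log(m\Lambda))$ halvings of its inverse give $x$.

\begin{lemma}\label{lem:price}
Let $A$ be near with leak $c\le\beta$. Suppose that the Newton step stalls and that its result $A'$ is near. Then the surplus after the price step has squared norm at most $\rho^2-\gamma^2/2$.
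\end{lemma}

\begin{proof}
Write $A'=A'^\circ+B+C'$ and let $\Gamma=\sum_a[(A'^\circ_a)^*,C'_a]$. This matrix is a shear, and $\ip\Gamma{Y'}=\ip{C'}{[A'^\circ,Y']}$ for all shears $Y'$. By the choice of $Y$, the tuple $C'+YBY$ is orthogonal to every $[A^\circ,Y']$. Hence, for $\norm{Y'}=1$,
\[
\ip\Gamma{Y'}=\ip{C'}{[A'^\circ-A^\circ,Y']}-\ip{YBY}{[A^\circ,Y']}\le2\beta c'+4\Lambda^3\beta c^2 .
\]
Since the step stalls, $\norm\Gamma\le5\Lambda^3\beta c'$.

The price step produces $A'^\circ+xC'+B/x$, and
\[
r(A'^\circ+xC')=r(A'^\circ)+x^2\mu(C')-x(\Gamma+\Gamma^*).
\]
We have $xc'\le1$. By (\ref{eq:basic}) and (\ref{eq:near}), the new surplus therefore differs from $\hat r+x^2\mu(C')$ by at most $10\Lambda^3\beta+16\Lambda\beta\le\Lambda^{-6}$.

Let $t=(xc')^2\in[\gamma/4,\gamma]$. The term $x^2\mu(C')$ moves $t$ units of surplus from $U$ to $U^\perp$. By (S2) its inner product with $\hat r$ is at most $-2\gamma t$, and its squared norm is at most $2t^2$. With (S3) we obtain
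\[
\norm{\hat r+x^2\mu(C')}^2\le\rho^2+\gamma^2/4-4\gamma t+2t^2\le\rho^2-5\gamma^2/8 .
\]
The error $\Lambda^{-6}$ adds at most $3\Lambda^{-5}\le\gamma^2/8$.
\end{proof}

\subsection{Whole procedure}

The algorithm is listed in Figure~\ref{fig:algo}. It maintains the product $g$ of all scalings applied so far and the tuple $A=g\cdot A^0$. The number $q$ and the jump come from the following lemma, which we prove in Section~\ref{sec:extract}.

\begin{lemma}\label{lem:jump}
There are a number $q=\poly$ and a procedure, the \emph{jump}, that uses at most $q/2$ operations and has the following property. Let $A$ be near, with $\norm{A^\circ-\hat A^\circ}\le\beta$ and leak at most $2^{-2^q}$. Let $\eta$ be the least leak that can be obtained from $A$ by a shear of norm at most one. Then the jump finds a shear of norm at most $\beta$ that leads to a leak of at most $\min(\beta,\sqrt\eta)$.
\end{lemma}

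\begin{figure}[t]
\centerline{\framebox{\parbox{0.95\textwidth}{
\begin{tabbing}
55\=555\=555\=555\=\kill
\>Apply the scaling $\bigoplus_ic_0^{-i}I$;\\[0.3em]
\>{\bf While} $\norm{r(A)}>\epsilon$\\[0.3em]
\>\>Compute $\gamma$ and $\tau$, and apply the scaling of Lemma~\ref{lem:split};\\[0.3em]
\>\>{\bf If} the first alternative holds, start the next iteration;\\[0.3em]
\>\>{\bf For} $j=1,\ldots,q+1$\\[0.3em]
\>\>\>{\bf If} $j=q+1$, apply the shear found by the jump;\\[0.3em]
\>\>\>{\bf If} the leak is zero, return the subspace $g^{-1}U$;\\[0.3em]
\>\>\>Make a Newton step;\\[0.3em]
\>\>\>{\bf If} it stalls, make a price step and leave the inner loop;\\[0.3em]
\>Return $g$;
\end{tabbing}}}}
\caption{The scaling algorithm. An iteration is one pass through the outer loop.}\label{fig:algo}
\end{figure}

\begin{lemma}\label{lem:inner}
The inner loop either returns a violating subspace of $A^0$ or ends with a price step to which Lemma~\ref{lem:price} applies.
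\end{lemma}

\begin{proof}
Let $c_j$ be the leak at the start of round $j$, so that $c_1\le\beta$. As long as no step stalls, $c_{j+1}<c_j^2$. With Section~\ref{sec:poly} in mind we use only $c_{j+1}\le2c_j^2$. It implies $c_j\le\beta$, $\sum_jc_j\le2\beta$ and $c_{q+1}\le2^{-2^q}$. The Newton steps of the first $q$ rounds move $A^\circ$ by at most $8\Lambda\beta^2$ in total. The jump and the last Newton step add at most $4\beta^2+4\Lambda\beta^2$. The sum is below $\beta/2$. By induction, all tuples before the price step are near, and Lemma~\ref{lem:jump} applies in round $q+1$.

If the leak vanishes, $U$ is closed, and $g^{-1}U$ is violating by (\ref{eq:neg}). Suppose that round $q+1$ is reached and that the leak $c$ after the jump is positive. The jump and the Newton step together form a shear of norm at most $\beta+\Lambda\beta\le1$. The new leak is therefore at least $\eta\ge c^2$, and the step stalls.
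\end{proof}

\begin{theorem}\label{thm:main}
For every instance, the algorithm in Figure~\ref{fig:algo} returns a scaling $g$ with $\norm{r(g\cdot A^0)}\le\epsilon$ or a violating subspace. It makes $O(n^5\log(n/\epsilon))$ iterations. The number of arithmetic operations and comparisons is polynomial in $n$, $m$ and $\log(1/\epsilon)$, independently of $A^0$ and $\sigma$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:split}, \ref{lem:price} and~\ref{lem:inner}, a completed iteration decreases $\rho^2$ by at least $\gamma^2/(200n^2)\ge\rho^2/(51200n^5)$. Initially $\rho\le2n$. An iteration takes $\poly$ operations.
\end{proof}

\subsection{Extraction of the Closed Subspace}\label{sec:extract}

We prove Lemma~\ref{lem:jump}. Suppose first that $U$ is exactly closed. For small integer demands it is a familiar idea to read off $U$ from the kernel of a generic block matrix that has one copy of $V_i$ for each unit of demand~\cite{Schofield,IQS,IOS}. Our gap may be as small as $1/\Lambda$, and that matrix would have exponential size. We therefore process the demands bit by bit, as in capacity scaling~\cite{EK}, and pass to a cokernel after each bit. This keeps the dimensions polynomial.

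A statement holds \emph{generically} if it holds on a nonempty Zariski open set. The point of the next lemma is that one generic choice works for all $E$.

\begin{lemma}\label{lem:generic}
Let $\M$ be a linear space of maps from $V$ to a space $T$, and put $d(E)=\dim\M E$ for subspaces $E\subseteq V$, where $\M E$ is the span of all images of $E$. For generic $M_1,\ldots,M_J\in\M$, the map $M=[M_1\cdots M_J]:V^J\to T$ satisfies, for every $E$,
\[
\dim(\M E+\im M)-Jn\ge\min\Big(d(E)-J\dim E,\ \min_{E'\supsetneq E}\big(d(E')-J\dim E'\big)-n^2\Big).
\]
\end{lemma}

\begin{proof}
Fix integers $e<e'$ and $s$. Consider the constructible set of all $(M,E,E',v)$ such that $E\subset E'$ have dimensions $e$ and $e'$, $d(E')-d(E)=s$, the components of $v\in(E'/E)^J$ span $E'/E$, and $\sum_jM_jv_j=0$ in $T/\M E$. For fixed $(E,E',v)$, the linear map $M\mapsto\sum_jM_jv_j$ is onto $\M E'/\M E$, so the last condition has codimension $s$. The pairs $(E,E')$ form a variety of dimension at most $n^2$. Hence the fiber of our set over a generic $M$ has dimension at most $n^2+J(e'-e)-s$, and it is empty if this number is negative. Choose $M$ generic for all the finitely many triples $(e,e',s)$.

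Given $E$, let $\kappa$ be the dimension of the kernel of the induced map $(V/E)^J\to T/\M E$. The left side of the claim equals $d(E)-J\dim E-\kappa$. If $\kappa=0$, we are done. Otherwise the nonzero kernel vectors belonging to some triple form a set of dimension $\kappa$. So $\kappa\le n^2+J\dim(E'/E)-d(E')+d(E)$ for some $E'\supsetneq E$.
\end{proof}

Let $w$ be an integer vector indexed by the vertices. We say that $w$ \emph{isolates} the closed subspace $U$ of a tuple $A$ if $w(V)\le400n^5$ and every closed subspace $W$ satisfies
\begin{enumerate}
\item[(I1)] $w(W)\ge-400n^5$;
\item[(I2)] $w(W)\ge w(U)+3n^2\dim(W/U)$ if $W\supseteq U$;
\item[(I3)] $w(W)\ge w(U)$ if $W\subseteq U$.
\end{enumerate}

\begin{lemma}\label{lem:formula}
Suppose that we are given the quiver, the numbers $n_i$ and $\dim(U\cap V_i)$, and $w$ with $|w_i|<2^b$. In time polynomial in $n,m,b$ we can construct a division-free arithmetic circuit for a matrix $\Psi(A,Z)$, where $Z$ is a vector of additional variables, with the following property. Whenever $w$ isolates a subspace $U$ of $A$ with these dimensions, $\im\Psi(A,Z)\subseteq U$ for all $Z$, with equality for some real $Z$.
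\end{lemma}

\begin{proof}
Let $\mathcal A$ be the algebra generated by the $A_a$ and the projectors $\pi_i$ onto the $V_i$. Let $J=410n^5$ and $w^t=\lfloor w/2^{b-t}\rfloor$ for $0\le t\le b$. Then $w^t(W)\ge-400n^5-n$ for closed $W$, and $w^t(V)\le400n^5$. We construct spaces $T_t$ of dimension $Jn+w^t(V)$ and linear spaces $\M_t$ of maps $V\to T_t$ with $\M_t\mathcal A=\M_t$ such that every closed $W$ satisfies
\begin{equation}\label{eq:inv}
J\dim W+\min(w^t(W),3n^3)\le\dim\M_tW\le J\dim W+w^t(W).
\end{equation}
For a space with $\M\mathcal A=\M$, replacing $E'$ by the closed subspace $\mathcal AE'$ does not change $d(E')$. So only closed $E'$ have to be considered in Lemma~\ref{lem:generic}.

\emph{The induction.} Let $T_0$ be the direct sum of $J+w^0_i$ copies of each $V_i$. Let $\M_0$ consist of all maps whose component in each copy of $V_i$ lies in $\pi_i\mathcal A$. Then the upper bound in (\ref{eq:inv}) is an equality.

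To go from $t$ to $t+1$, write $w^{t+1}=2w^t+e$ with $e\in\{0,1\}^k$, and put
\[
T=T_t\oplus T_t\oplus\bigoplus_{e_i=1}V_i,\qquad\M=\M_t\oplus\M_t\oplus\bigoplus_{e_i=1}\pi_i\mathcal A .
\]
Then $\M$ satisfies (\ref{eq:inv}) with $2J$ and $w^{t+1}$ in place of $J$ and $w^t$. In particular, for closed $W'\supsetneq W$,
\[
\dim\M W'-J\dim W'-n^2\ge J\dim W'-400n^5-n-n^2\ge J\dim W+3n^3 .
\]
For generic $M\in\M^J$ and all closed $W$, Lemma~\ref{lem:generic} now gives
\[
\dim(\M W+\im M)-Jn\ge J\dim W+\min(w^{t+1}(W),3n^3).
\]
The case $W=0$ shows that $M$ is injective. Let $T_{t+1}=T/\im M$, and let $\M_{t+1}$ be $\M$ followed by the quotient map. The last inequality is the lower bound in (\ref{eq:inv}). The upper bound holds because the quotient map annihilates $M(W^J)\subseteq\M W$, which has dimension $J\dim W$.

\emph{The last step.} Let $\M=\M_b$ and $J'=J+n^2+1$, and let $M\in\M^{J'}$ be generic. By (I3), $w(U)\le0$, so (\ref{eq:inv}) gives $d(U)=J\dim U+w(U)$. For closed $W\supsetneq U$, (\ref{eq:inv}) and (I2) give
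\[
d(W)-d(U)\ge(J+3n^2)\dim(W/U)\ge J'\dim(W/U)+n^2 .
\]
By Lemma~\ref{lem:generic} with $E=U$, the induced map $(V/U)^{J'}\to T_b/\M U$ is injective. Thus $\ker M\subseteq U^{J'}$.

For closed $W\subseteq U$, (\ref{eq:inv}) and (I3) give $d(W)-J\dim W\ge w(U)$. Apply Lemma~\ref{lem:generic} to the restrictions of the maps to $U$, with $E=0$. It shows that $M_1U+\cdots+M_JU$ has codimension at most $n^2$ in $\M U$. Each further generic map lowers a positive codimension, so $M_1U+\cdots+M_{J'-1}U=\M U$. It follows that the last components of the vectors in $\ker M$ form exactly $U$. It also follows that $M$ has the known rank $\kappa=J\dim U+w(U)+J'(n-\dim U)$.

\emph{The circuit.} Every generic choice is made with fresh variables, which together form $Z$. A space of maps $V\to T$ is represented by $n\dim T$ generators. A longer list is replaced by that many linear combinations with variable coefficients. Generators of $\mathcal A$ are obtained from the $\pi_i$ in $n$ rounds, each of which appends the products with all $A_a$ and shortens the list again. The quotient map $T\to T/\im M$ is given by the last $\dim T-Jn$ rows of the adjugate of a square matrix $[M\ R]$, where $R$ has variable entries. In the last step we take variable matrices $R_1,R_2$ such that $F=R_2MR_1$ has order $\kappa$. We let $\Psi$ consist of the last $n$ rows of
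\[
\det(F)\,I-R_1\,\mathrm{adj}(F)\,R_2M .
\]
Generically $F$ is invertible, and then this matrix has image $\ker M$. Determinants and adjugates have division-free circuits of polynomial size~\cite{Berkowitz}.

At each stage, given good values of the earlier variables, the good values of the new variables are dense. So $\im\Psi(A,Z)=U$ on a dense set of $Z$. The inclusion then holds everywhere by continuity. A nonzero minor of order $\dim U$ is a polynomial in $Z$ and does not vanish at all real points.
\end{proof}

The values of $Z$ must be chosen without knowing $A$, and they must be good in a quantitative sense. Call a subset of a real space \emph{tame} if it is defined by a first-order formula with a constant number of quantifier blocks, $\poly$ variables, and $2^{\poly}$ integer polynomials whose degrees and coefficient bitlengths are $2^{\poly}$. By quantifier elimination~\cite[Theorem~14.16]{BPR}, a tame set has a quantifier-free definition with bounds of the same form. The algorithm never carries out this elimination. Part (a) of the next lemma follows the construction of test points by Heintz and Schnorr~\cite{HS} and Koiran~\cite{Koiran}.

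\begin{lemma}\label{lem:tame}
(a) Let $\mathcal E\subseteq\R^s\times\R^{s'}$ be tame. With $\poly$ operations we can generate integer points $Z_0,\ldots,Z_s\in\R^{s'}$ of bitlength $2^{\poly}$ such that every fiber $\mathcal E_z=\{Z:(z,Z)\in\mathcal E\}$ with empty interior misses one of them. The points depend only on the bounds in the definition of $\mathcal E$.

(b) A nonempty compact tame set of positive reals has minimum at least $2^{-2^{\poly}}$.
\end{lemma}

\begin{proof}
(a) The tuples $(Z_0,\ldots,Z_s)$ that lie in a common fiber with empty interior form a tame set. Its dimension is at most $s+(s+1)(s'-1)<(s+1)s'$. Each of its points is therefore a zero of one of the nonzero polynomials in its quantifier-free definition. Let $2^p$, with $p=\poly$, exceed their degrees and bitlengths. Take the tuple whose $i$-th coordinate is $2^{2^{2pi}}$, computed by repeated squaring. Substituting $\xi^{2^{2p(i-1)}}$ for the $i$-th variable turns each of the polynomials into a univariate polynomial with the same coefficients, and $\xi=2^{2^{2p}}$ exceeds all its roots.

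(b) The minimum is a nonzero root of a nonzero integer polynomial of bitlength $2^{\poly}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:jump}]
Let $c$ be the leak of $A$, and let the shear $Y_*$ attain $\eta\le c$. By (\ref{eq:shear}) and Lemma~\ref{lem:rigid}, $\norm{Y_*}/\Lambda\le2c+2\beta\norm{Y_*}$, and so $\norm{Y_*}\le4\Lambda c$. Write $(I+Y_*)\cdot A=\bar A+C_*$, where $C_*$ is the block from $U$ to $U^\perp$. Then $\bar A$ is near and has leak zero. The tuple
\[
A_*=(I-Y_*)\cdot\bar A=A-C_*
\]
has distance $\eta$ from $A$, and $(I-Y_*)U$ is closed for it.

\emph{A compact family.} Let $N=8n^2/\gamma$, an integer. Compute $w_i=\lfloor N(\sigma_i+\tau)\rfloor$ by bisection; these integers have $O(\log\Lambda)$ bits. The matrix $H=N\mu(\bar A^\circ)-w$ differs from $N(r(\bar A^\circ)-\tau I)$ by a diagonal matrix with entries in $[0,1)$. By (S2), (S3) and (\ref{eq:near}),
\begin{equation}\label{eq:H}
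0\preceq H\preceq400n^4\text{ on }U,\qquad-400n^4\preceq H\preceq-3n^2\text{ on }U^\perp .
\end{equation}
Now let $\Pi$, $Y$ and $\bar A$ vary, with $N$, $w$ and the dimensions of $U$ fixed. Let $\K$ be the set of all pairs $((I-Y)\cdot\bar A,\Pi)$, where $\Pi$ is a graded orthogonal projector with these dimensions, $Y$ is a shear for $\Pi$ with $\norm Y\le1$, and $\bar A$ has norm at most $\Lambda$, has leak zero and satisfies (\ref{eq:H}). This set is compact and tame, and it contains our pair $(A_*,\Pi)$.

We claim that $w$ isolates $(I-Y)U$ for every member of $\K$. It suffices to show that $w$ isolates $U$ for $\bar A$. By (\ref{eq:cut}), a subspace $W'$ that is closed for $\bar A^\circ$ satisfies $w(W')\ge-\tr\Pi_{W'}H$, where $\Pi_{W'}$ is its projector. Equality holds for $U$ and $V$, so $w(V)\le400n^5$. If $W$ is closed for $\bar A$, then $W\cap U$ and $\Pp W$ are closed for $\bar A^\circ$, and $w(W)=w(W\cap U)+w(\Pp W)$. By (\ref{eq:H}),
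\[
w(W\cap U)\ge w(U)\ge-400n^5,\qquad w(\Pp W)\ge3n^2\dim\Pp W .
\]
These inequalities imply (I1)--(I3).

\emph{The procedure.} With $\Psi=\Psi(A,Z)$ from Lemma~\ref{lem:formula}, let $S=\Pi\Psi\Psi^*\Pi+\Pp$ and $h(A,\Pi,Z)=\det S\ge0$. For a member of $\K$, the polynomial $h$ does not vanish identically in $Z$, because $\Pi$ maps $(I-Y)U$ onto $U$. Let the points $Z_j$ be given by Lemma~\ref{lem:tame}(a) for the zero set of $h$. For each $j$ with $h(A,\Pi,Z_j)\ne0$, the jump computes the shear
\[
Y_j(A)=\text{the graded part of }-\Pp\Psi\Psi^*\Pi S^{-1}\text{ at }Z=Z_j .
\]
Among those of norm at most $\beta$, it returns one that leads to the least leak. This takes $\poly$ operations, and their number does not depend on $q$.

\emph{The analysis.} The sum $\sum_jh(\cdot,\cdot,Z_j)$ is positive on $\K$. By Lemma~\ref{lem:tame}(b), $h(A_*,\Pi,Z_j)\ge2^{-2^{\poly}}$ for some $j$. The entries of $Y_j$ are rational functions with denominator $h$, and all polynomials involved have degree and bitlength $2^{\poly}$. Since $\K$ lies in a ball of radius $O(\Lambda)$, there is a number $K=2^{2^{\poly}}$, independent of the input, such that $Y_j$ is defined and $K$-Lipschitz within distance $1/K$ of $A_*$. At $A_*$ the columns of $\Psi$ lie in $(I-Y_*)U$. So $\Pp\Psi=-Y_*\Pi\Psi$, and $Y_j(A_*)=Y_*$.

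Choose $q=\poly$ at least twice the number of operations of the jump, and so large that $c\le2^{-2^q}$ implies $8\Lambda K\sqrt c\le\beta$. Then $\norm{Y_j(A)-Y_*}\le K\eta$, and so $\norm{Y_j(A)}\le4\Lambda c+Kc\le\beta$. By (\ref{eq:shear}), the leak after $Y_j(A)$ is at most $\eta+3\Lambda K\eta\le\beta\sqrt\eta\le\min(\beta,\sqrt\eta)$.
\end{proof}

\subsection{General Marginals}

We return to matrices $A_1,\ldots,A_m$, now of format $\nu'\times\nu$. Let $\alpha\in\R^\nu$ and $\alpha'\in\R^{\nu'}$ be nonnegative nonincreasing vectors whose entries sum to one. The targets for $\sum_a\tilde A_a^*\tilde A_a$ and $\sum_a\tilde A_a\tilde A_a^*$ are $\diag(\alpha)$ and $\diag(\alpha')$. We use the standard encoding of spectra by flags. Where Franks~\cite{Franks} chooses the flags at random, we use Lemma~\ref{lem:tame}.

\begin{theorem}\label{thm:marginals}
There is a deterministic algorithm that either finds a scaling with both marginals within $\epsilon$ of their targets, or correctly reports that the targets cannot be approached arbitrarily well. The number of arithmetic operations and comparisons is polynomial in $\nu$, $\nu'$, $m$ and $\log(1/\epsilon)$.
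\end{theorem}

\begin{proof}
Consider the quiver
\[
\C^1\to\C^2\to\cdots\to\C^\nu\rightrightarrows\C^{\nu'}\to\cdots\to\C^2\to\C^1 .
\]
The $m$ middle arcs carry the $A_a$, and the maps on the other arcs form a parameter vector $Z$. The left vertex of dimension $i$ has demand $\alpha_{i+1}-\alpha_i$, and the right one has demand $\alpha'_i-\alpha'_{i+1}$, where $\alpha_{\nu+1}=\alpha'_{\nu'+1}=0$.

Suppose that the surplus has norm at most $\delta$. For the map $F:\C^{i-1}\to\C^i$ on the left, the spectrum of $FF^*$ is that of $F^*F$ with a zero added. By induction and Weyl's inequality, the eigenvalues of the outflow at the left vertex $i$ are within $i\delta$ of $\alpha_1-\alpha_{i+1},\ldots,\alpha_i-\alpha_{i+1}$. So the first marginal has its eigenvalues within $\nu\delta$ of $\alpha$, and the right side is symmetric. For $\delta=\epsilon/(2n^2)$, an approximate unitary diagonalization of the two marginals gives the required scaling.

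Conversely, suppose that the targets can be approached. On the left arc that leaves $\C^i$, put the rectangular diagonal matrix with entries $(\alpha_l-\alpha_{i+1})^{1/2}$, $l\le i$, and proceed symmetrically on the right. With better and better scalings of $A$ in the middle, the surplus tends to zero. Since $\sigma(W)$ takes only finitely many values, one of these tuples has no violating subspace. Undoing its scaling gives a $Z$ for which $(A,Z)$ has none.

Grassmannians are projective, so having a closed subspace of given dimensions is a Zariski closed condition on $Z$. Hence the real $Z$ for which $(A,Z)$ has a violating subspace form a set with empty interior. The set of all such pairs $(A,Z)$ is a union over at most $2^n$ dimension vectors. It is tame, with bounds that do not depend on $\alpha$ and $\alpha'$. We run the algorithm of Theorem~\ref{thm:main} with accuracy $\delta$ for each point of Lemma~\ref{lem:tame}(a). If the targets can be approached, one of the runs returns a scaling.
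\end{proof}

\subsection{A Remark on Arithmetic}

On rational input, all numbers in the algorithm are rational. Their bitlength is not controlled, for two reasons. Each Newton step may multiply it by a polynomial factor, and the jump uses integers with exponentially many bits.

\section{Polynomial Time}\label{sec:poly}

We now specialize to doubly stochastic scaling: $k=2$, $n_1=n_2=\nu$ and $\sigma=(-1,1)$. After clearing denominators, the entries of $A^0$ are Gaussian integers. We show that the leak of a scalable instance never falls below a number of polynomial bitlength. This allows us to round. It also means that the jump is executed only if the input is long enough to pay for it.

\subsection{A Bound on the Prices}

For a scaling $g=g_1\oplus g_2$ let $\chi(g)=|\det g_2/\det g_1|$. The next lemma is a form of the capacity bound of~\cite{GGOW}.

\begin{lemma}\label{lem:chi}
If $A^0$ has no violating subspace and $\norm{g\cdot A^0}\le2\Lambda$, then $\chi(g)\le(2m\Lambda n^3)^n$.
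\end{lemma}

\begin{proof}
The assumption says that $\dim\sum_aA^0_aE\ge\dim E$ for all $E\subseteq V_1$. By the theorem of Derksen and Makam~\cite{DerksenMakam}, there are then $\nu\times\nu$ matrices $Z_a$ such that $\sum_aA^0_a\otimes Z_a$ is invertible, where $A^0_a$ is viewed as a $\nu\times\nu$ matrix. The determinant has degree $\nu^2$, so the entries of the $Z_a$ can be taken from $\{0,\ldots,\nu^2\}$. Its absolute value is then at least one, and after scaling by $g$ it is at least $\chi(g)^\nu$. The scaled matrix has order $\nu^2$ and operator norm at most $2m\Lambda n^3$.
\end{proof}

Let $X$ be the product of the factors $x$ of all price steps so far. A price step multiplies $\chi(g)$ by $x^{-\sigma(U)}$. This is at least $x$, because $\sigma(U)$ is a negative integer by (\ref{eq:neg}). The initial scaling has $\chi=c_0^{-\nu}$. There are $\poly$ other factors of $g$, and they and their inverses have norm $\Lambda^{O(1)}$. This will remain true for the rounding errors introduced below. So there is a number $\Theta=2^{\poly}$ such that
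\[
\chi(g)\ge X/(c_0^\nu\Theta),\qquad\norm g,\norm{g^{-1}}\le c_0^2\Theta X .
\]
Let $\Xi=c_0^n\Theta(2m\Lambda n^3)^n$. This integer has polynomial bitlength and can be computed with $\poly$ operations.

\subsection{The Iteration, Revisited}

We change the algorithm in two places.
\begin{enumerate}
\item At the start of the inner loop, and after each shear or rounding within it, we compare the leak $c$ with $X/\Xi$. If $c<X/\Xi$, we report that the input is not scalable and stop.
\item After each Newton step that does not stall, and at the end of each iteration, we round the real and imaginary parts of the entries of $g$ to the nearest multiples of $\Xi^{-30}$. We then recompute $A=g\cdot A^0$.
\end{enumerate}

\begin{lemma}\label{lem:modified}
The modified algorithm is correct and makes $O(n^5\log(n/\epsilon))$ iterations. As long as it runs, $\norm g,\norm{g^{-1}}\le\Xi^2$. Every leak that passes the test is at least $1/\Xi$.
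\end{lemma}

\begin{proof}
A price step at leak $c'$ has $x\le1/c'\le\Xi/X$. So $1\le X\le\Xi$ throughout, which gives the bounds on $g$ and on the leak.

Suppose that the algorithm stops because $c<X/\Xi$. Choose $x>\Xi/X$ with $xc\le1$. Applying $\Pi+x\Pp$ would give a tuple of norm at most $2\Lambda$ and a scaling with $\chi>\Xi/(c_0^\nu\Theta)$. By Lemma~\ref{lem:chi} there is a violating subspace, so the report is correct.

A rounding replaces $g$ by $(I+E)g$ with $\norm E\le n\Xi^{-28}$, and it changes $A$ by at most $\Xi^{-26}$. After a Newton step that started at leak $c_j\ge1/\Xi$, this is at most $\beta c_j^2$. Hence $c_{j+1}\le2c_j^2$, and the roundings in one inner loop move $A^\circ$ and $B$ by at most $2\beta^3$ in total. The proof of Lemma~\ref{lem:inner} leaves room for both effects. No rounding takes place between the jump, the step that stalls and the price step, so Lemmas~\ref{lem:price} and~\ref{lem:jump} apply unchanged.

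Finally, an iteration decreases $\rho^2$ by at least $\gamma^2/(200n^2)\ge\Lambda^{-3}$. By (\ref{eq:basic}), the rounding at its end takes back less than half of this.
\end{proof}

\subsection{Putting Everything Together}

\begin{theorem}\label{thm:strong}
Given $m$ matrices of order $\nu$ with Gaussian rational entries and a rational $\epsilon\in(0,1]$, the modified algorithm finds an $\epsilon$-doubly stochastic scaling or correctly reports that the input is not scalable. The number of arithmetic operations, comparisons and roundings is polynomial in $\nu$, $m$ and $\log(1/\epsilon)$. All numbers have bitlength polynomial in the length of the input.
\end{theorem}

\begin{proof}
Correctness and the number of operations follow from Lemma~\ref{lem:modified}. After a rounding, the entries of $g$ have $O(\log\Xi)$ bits. Between two roundings the algorithm calls Lemma~\ref{lem:split} at most once and executes the jump at most once. Apart from this, it solves a constant number of linear systems and forms a constant number of matrix products per arc, which can be done with polynomial bitlength~\cite{GLS}. The procedure of Lemma~\ref{lem:split} keeps its own iterates at $\poly$ bits.

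It remains to consider the jump. It is executed only at a leak $c$ with $1/\Xi\le c\le2^{-2^q}$, and then $2^q\le\log_2\Xi$. Each of its at most $q/2$ operations at most triples the largest bitlength. So the jump multiplies the bitlength by at most $3^{q/2}\le\log_2\Xi$, which is polynomial in the length of the input.
\end{proof}

\section{Conclusion}

We have not optimized the cost of an iteration. The polynomial $q$ comes from general bounds for quantifier elimination and is large. It would be useful to have an explicit and well-conditioned choice of the parameters in Lemma~\ref{lem:formula}.

Theorem~\ref{thm:strong} uses rounding. We do not know a deterministic algorithm that keeps the bitlength polynomial with the four arithmetic operations and comparisons alone. We also do not know whether the bitlength can be kept polynomial for the general marginals of Theorem~\ref{thm:marginals}.

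Our analysis uses that each unit of flow joins exactly two directions, so that the flow across a gap moves the surpluses towards each other. This fails for tensors of order three, and a comparable algorithm for tensor scaling remains an open problem.

\end{document}
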